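\documentclass[12pt]{article}
\title{Motivic zeta functions of degenerating hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}
\def\C{{\mathbf C}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\LL{{\mathbf L}}
\def\HH{{\mathbf H}}
\def\G{{\mathbf G}_m}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\m{{\mathfrak m}}
\def\Spec{\mathrm{Spec}\,}
\def\Pic{\mathrm{Pic}}
\def\dlog{d\log}
\newcommand{\stm}[1]{\par\vspace{0.2cm}{\bf #1}.}
\newcommand{\pf}{\par\vspace{0.12cm}{\em Proof}. }
\newcommand{\qd}{ Q.E.D.\par\vspace{0.2cm}}

\begin{document}
\maketitle

\section{Introduction}

In [H-N 2], Halle and Nicaise asked whether an analogue of Igusa's monodromy
conjecture holds for degenerating varieties with trivial canonical bundle.
We answer this question for hyperk\"ahler varieties. Put $K:=\C((t))$.
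A smooth projective $K$-variety $X$ of dimension $2n$ is called
{\em hyperk\"ahler} if
\begin{enumerate}
\item $X_{\bar K}$ is connected and simply connected,
\item $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$.
\end{enumerate}
Let $\omega$ be a volume form on $X$. The {\em motivic zeta function}
$Z_{X,\omega}(T)$ is the generating series of the motivic volumes of $X$
over the fields $\C((t^{1/d}))$. Its coefficients lie in $\cM^{\hat\mu}$, the
Grothendieck ring of complex varieties with $\hat\mu$-action, with the class
$\LL$ of the affine line inverted. Take a model of $X$ whose special fiber
$\sum N_iE_i$ has simple normal crossings, and let $\nu_i$ be the order along
$E_i$ of the logarithmic form $\omega\wedge\dlog t$. By [H-N 2, \S 2.3],
\begin{equation}\label{snc}
Z_{X,\omega}(T)=\sum_{J\neq\emptyset}(\LL-1)^{|J|-1}[\tilde E^{\circ}_J]
\prod_{j\in J}\frac{\LL^{-\nu_j}T^{N_j}}{1-\LL^{-\nu_j}T^{N_j}},
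\end{equation}
where $\tilde E^{\circ}_J$ is the usual cyclic cover of the open stratum
$E^{\circ}_J$. One says that $X$ has the {\em monodromy property} if
\begin{equation}\label{mp}
Z_{X,\omega}(T)\in\cM^{\hat\mu}\Big[T,\frac{1}{1-\LL^aT^b}\Big]_{a/b\in S}
\end{equation}
for a finite set $S\subset\Q$ such that $\exp(2\pi is)$ is a monodromy
eigenvalue on $H^*(X_{\bar K},\Q)$ for all $s\in S$.

Let us call $e\in\Q$ a {\em monodromy exponent} of $X$ if $\exp(2\pi ie)$ is
a monodromy eigenvalue on $H^2(X_{\bar K},\Q)$. The set of monodromy
exponents is stable under $e\mapsto -e$ and $e\mapsto e+1$. Our main results
are the following.

\stm{Theorem 14} {\em Let $X$ be a hyperk\"ahler variety of dimension $2n$
over $K$. Then (\ref{mp}) holds for a finite set $S$, each element of which
is a sum of $n$ monodromy exponents.}

\stm{Corollary 15} {\em Every hyperk\"ahler variety over $K$ has the
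monodromy property. The required eigenvalues all occur on the middle
cohomology.}
\vspace{0.2cm}

There is no assumption on the deformation type of $X$ or on the type of the
degeneration, and the coefficient ring is neither completed nor specialized.
The monodromy property has been proved for abelian varieties and for varieties
with an equivariant Kulikov model ([H-N 1], [H-N 2]), for Kummer surfaces
([Ov]), and for many K3 surfaces with a triple-point-free model ([Ja]).
Pagano [Pa] showed that it passes from a surface to its Hilbert schemes of
points. An equivariant Kulikov model forces the zeta function to have a single
pole, and a quartic surface can already have two ([H-N 2]). So the problem is
to account for the further poles. We do not treat strict Calabi-Yau varieties.

The proof has two parts. In the first (Theorem 13), we show that a minimal
dlt model of $X$ is, formally locally and up to a Kummer cover, the product of
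a toric degeneration and a twistor deformation of a symplectic singularity.
The twistor parameters are periods of $\sigma$, so their orders in $t$ are
monodromy exponents. In the second (Theorem 7), we show that the motivic
volume of a fiber of a twistor deformation behaves like a polynomial of degree
at most $n$ in the absolute values of the parameters. This comes from a formal
$\G$-action rescaling the symplectic form.

We use the period map of Kaledin and Verbitsky [K-V] and the twistor
deformations of [Ka 1] and [Na]. The product decomposition and the rescaling
action are relative versions of results of Kaledin [Ka 2]. Lemma 10 is a
variant of the local triviality theorems of Namikawa [Na, Theorems 17, 19].
For degenerations with finite monodromy, the link between minimal models and
symplectic singularities is in [KLSV]. Namikawa and Odaka [N-O] proved that
the rescaling action can be given positive weights for singularities of
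smoothable projective symplectic varieties. Since we allow infinite monodromy,
we work instead with weights of both signs. The resulting recursion is
analogous to the homogeneity of Shalika germs.

In \S 2 we collect what is needed about motivic volumes. In \S 3 we study
twistor deformations of formal germs, and in \S 4 their volumes. \S 5 describes
the local structure of a minimal model. The main results are proved in \S 6,
and \S 7 contains an example.

\section{Motivic volumes}

(i) {\bf Volumes}: All fields contain $\C$. Let $\kappa$ be a field, and put
$F:=\kappa((\pi))$, with valuation $v$. For a $\kappa$-variety $S$, let $\cM_S$
be the Grothendieck ring of $S$-varieties with all rational powers of $\LL$
adjoined. It is a free module over the usual localized ring, so an identity in
the latter may be checked in $\cM_S$.

Let $Y$ be a smooth quasi-compact rigid $F$-variety with a nowhere vanishing
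top form $\omega$. Suppose that the reduced special fiber of a formal model of
$Y$ maps to $S$; we call this a {\em reduction map}. The {\em volume} of $Y$ is
$$\sum_C[C\to S]\,\LL^{-\mathrm{ord}_C\omega}\in\cM_S,$$
where $C$ runs through the components of the special fiber of a weak N\'eron
model dominating the given model. We use the following facts ([L-S], [Ni]).
The volume is independent of the weak N\'eron model and is multiplicative in
products. It does not change if $Y$ is replaced by a quasi-compact open subset
with the same unramified points. Its fiber at a point $x\in S$ is the volume,
over $\kappa(x)((\pi))$, of the tube of $x$.

We identify loci with the same unramified points; thus a strict inequality
$v(z)>c$ defines a closed disc. We write $g\sim\pi^m$ for
$v(g\pi^{-m}-1)>0$. The disc $\{z\sim\pi^m\}$ has volume $1$ for $\dlog z$.

\stm{Lemma 1} {\em Let $Y$ be an affinoid with a reduction map to $S$, and let
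$g_1,\dots,g_p\in\cO(Y)$. Assume that $Y$ is smooth where $g:=\prod g_i\neq0$,
and that $\omega$ generates the module of top forms over $\cO(Y)[1/g]$. Then
the volumes of the loci $\{g_1\sim\pi^{m_1},\dots,g_p\sim\pi^{m_p}\}$,
$m\in\Z^p$, lie in a finitely generated $\Z[\LL^{\pm1}]$-submodule of $\cM_S$.}

\pf By [Te] we resolve a model of the closure of $\{g\neq0\}$, so that
$\{\pi g=0\}$ becomes a simple normal crossing divisor. Unramified points reduce
to the locus that is smooth over $\kappa[[\pi]]$. Stratify the special fiber
of this locus by the horizontal components of the divisor. Consider a connected
stratum lying on exactly $s$ of them, and let $U$ be the $\G^s$-bundle of
leading coefficients of their equations. The points over this stratum with
prescribed orders of contact have volume $[U]\LL^a$ for some integer $a$. The
orders of the $g_i$ are determined by the orders of contact. Their leading
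coefficients are functions on $U$ that are independent of these orders. The
finitely many subvarieties on which these functions equal $1$ give the
generators.\qd

(ii) {\bf Degrees}: A {\em degree} on a ring is a grading by a finite subgroup
of $\Q/\Z$, that is, an action of a finite cyclic group. Consider a formal
scheme $\mathrm{Spf}\,\kappa[z'][[z'']]/I$, where $z'$ and $z''$ are sets of
homogeneous variables and $I$ is homogeneous. We attach to it a rigid
$F$-variety as follows. Write each variable of degree $\alpha$ as
$\pi^{\alpha}$ times an ordinary coordinate, divide each equation of degree
$\beta$ by $\pi^{\beta}$, and impose $v(z')\geq0$, $v(z'')>0$. At an unramified
point, a function of degree $\alpha$ thus takes a value in
$\pi^{\alpha}\bar\kappa((\pi))$. The reduction of such a point is fixed by the
cyclic group. If $\omega$ has degree $\beta$, then $\pi^{-\beta}\omega$ is
defined over $F$, and the volume for $\omega$ is defined to be $\LL^{-\beta}$
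times the volume for $\pi^{-\beta}\omega$. All loci below are understood in
this sense.
\vspace{0.15cm}

(iii) {\bf Slopes}: Let $f$ be a function from $m^0+\Z^p_{\geq0}\subset\Q^p$
to $\cM_S$. For a linear form $\ell$ on $\Q^p$, put
$$(\Delta_{\ell,h}f)(m):=f(m+h)-\LL^{-\ell(h)}f(m).$$

{\bf Definition}. Let $\Sigma$ be a set of linear forms. We say that $f$
{\em has slopes in} $\Sigma$ if there are $N\geq1$ and
$\ell_1,\dots,\ell_q\in\Sigma$, not necessarily distinct, such that
\begin{equation}\label{slope}
\Delta_{\ell_1,h_1}\cdots\Delta_{\ell_q,h_q}f=0
\quad\mbox{for all }h_1,\dots,h_q\in N\Z^p_{\geq0}.
\end{equation}

This property is preserved by sums, shifts, push-forward and restriction to a
rational ray. It is preserved by multiplication with an integer-valued
polynomial, by induction on the degree. Multiplication by $\LL^{-\ell(m)}$ adds
$\ell$ to the slopes.

\stm{Lemma 2} {\em Assume that the values of $f$ lie in a finitely generated
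$\Z[\LL^{\pm1}]$-submodule of $\cM_S$. If the fiber of $f$ at every point of
$S$ has slopes in $\Sigma$, then so does $f$.}

\pf Take a relation (\ref{slope}) for the fiber at a generic point $\eta$ of
$S$, with $N$ so divisible that all $\ell_i(h_i)$ are integers. The values of
its left hand side generate a finitely generated module, because
$\Z[\LL^{\pm1}]$ is noetherian. They vanish in
$\cM_{\kappa(\eta)}=\varinjlim_{U\ni\eta}\cM_U$, hence on one open neighborhood
$U$ of $\eta$. Apply noetherian induction to $S\setminus U$.\qd

\section{Twistor germs}

Let $Q:=\kappa[[x_1,\dots,x_r]]$. Let $A$ be a complete local noetherian
$Q$-algebra with maximal ideal $\m$, residue field $\kappa$, and a $Q$-linear
Poisson bracket. Differentials of $A$ are the continuous ones. For a scheme of
finite type over $A$, we use the coherent sheaves of differentials that extend
them.

A {\em symplectic resolution} of $A/Q$ is a projective morphism
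$\rho:Y\to\Spec A$ with the following properties.
\begin{enumerate}
\item $\dim Y=\dim A$, $H^0(Y,\cO_Y)=A$, and $H^i(Y,\cO_Y)=0$ for $i>0$.
\item $Y$ is regular, and $x_1,\dots,x_r$ are part of a regular system of
parameters at every closed point.
\item The bracket is induced by a closed non-degenerate
$\sigma\in H^0(Y,\Omega^2_{Y/Q})$.
\end{enumerate}
Such a $\rho$ is birational. It remains a symplectic resolution when we extend
$\kappa$ or set $x_j=0$. The {\em period} is the class
$[\sigma]\in\HH^2(Y,\Omega^{\cdot}_{Y/Q})$. This module carries the Gauss-Manin
connection $\nabla$, and Chern classes of line bundles are horizontal. We write
$E$ for the closed fiber of $\rho$.

\stm{Lemma 3} {\em Let $Y$ be a symplectic resolution of $A/Q$.}

(1) {\em If $\partial$ is a derivation of $Q$ and
$\nabla_{\partial}[\sigma]=c[\sigma]$ with $c\in\kappa$, then $\partial$ lifts
to a vector field $\xi$ on $Y$ with $L_{\xi}\sigma=c\sigma$.}

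(2) {\em If $\lambda\in\Pic(Y)\otimes\kappa$ has degree $0$ on all curves in
$E$, then $\lambda=0$.}

(3) {\em Assume that $[\sigma]=\sum h_jc_1(\lambda_j)$ with $h_j\in Q$ and
$\lambda_j\in\Pic(Y)\otimes\kappa$. If $C$ is a $1$-cycle in the fiber over a
geometric point $z$ of $\Spec A$, then $\sum h_j(z)(\lambda_j\cdot C)=0$.}

\pf (1): Choose local lifts $\xi_i$ of $\partial$. The \v{C}ech cocycle
$(L_{\xi_i}\sigma-c\sigma,\ \iota_{\xi_j-\xi_i}\sigma)$ defines a class in
$\HH^2(\Omega^{\geq1}_{Y/Q})$. Its image in $\HH^2(\Omega^{\cdot}_{Y/Q})$ is
$\nabla_{\partial}[\sigma]-c[\sigma]=0$. Since $H^1(\cO_Y)=0$, the cocycle is
the coboundary of $1$-forms $\iota_{\eta_i}\sigma$. The fields $\xi_i-\eta_i$
patch together.

(2): Expanding $\lambda$ in a $\Q$-basis of $\kappa$, we reduce to showing that
a numerically trivial line bundle $L$ is torsion. Let $E_k$ be defined by
$\m^k$. By the theorem on formal functions,
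$H^1(\cO_{E_l})\to H^1(\cO_{E_k})$ is zero for $l\gg k$. Hence
$\Pic^0(E_l)\to\Pic^0(E_k)$ is trivial, and $L|_{E_k}$ is torsion. Its order
does not depend on $k$, because the kernel of $\Pic(E_k)\to\Pic(E_1)$ is
unipotent. The Grothendieck existence theorem finishes the proof.

(3): Pull the equality back to the normalization of a component of $C$, on which
$\sigma$ vanishes (cf. [Ka 1], [Na, Proposition 23]).\qd

{\bf Definition}. Put $P:=\kappa[[y_1,\dots,y_r]]$. A {\em twistor germ} of type
$(n,r)$ is a Poisson $P$-algebra $A$ as above, of dimension $2n+r$, with a
degree for which the $y_j$ and the bracket are homogeneous. We require that,
after some extension of $\kappa$, there are a symplectic resolution $Y$ and
classes $\lambda_j\in\Pic(Y)\otimes\kappa$ such that
\begin{itemize}
\item[(T1)] $[\sigma]=\sum_jy_j\,c_1(\lambda_j)$,
\item[(T2)] for each non-zero effective $1$-cycle $C$ in a geometric fiber of
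$\rho$, some $\lambda_j\cdot C$ is non-zero.
\end{itemize}
The cyclic group is not required to act on $Y$. We say that the bracket
{\em vanishes at the origin} if $\{\m,\m\}\subset\m$.

\stm{Lemma 4} {\em Let $A$ be a twistor germ of type $(n,r)$.}

(1) {\em $\rho$ is an isomorphism over any point at which the values of the
$y_j$ are linearly independent over the extended field $\kappa$. In particular,
$A$ is regular if $r=0$.}

(2) {\em If the bracket does not vanish at the origin, then $A=A'[[p,q]]$. Here
$A'$ is a twistor germ of type $(n-1,r)$, and $p,q$ are homogeneous, Poisson
commute with $A'$, and satisfy $\{p,q\}=1$.}

(3) {\em If the bracket vanishes at the origin, then every derivation of $A$
preserving the ideal $(y_1,\dots,y_r)$ preserves $\m$.}

\pf (1): By (T2) and Lemma 3 (3), the fiber contains no curve.

(2): Take homogeneous $p,q\in\m$ such that $\{p,q\}$ is a unit. Then the
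Hamiltonian field $H_p$ is a unit multiple of $\partial/\partial q$ for a
decomposition $A=A_1[[q]]$, so it is surjective. Thus we can change $q$ so that
$\{p,q\}=1$. Now $H_p$ and $H_q$ commute, and $A=A'[[p,q]]$ for their common
kernel $A'\cong A/(p,q)$. The subscheme $\{p=q=0\}$ of $Y$ is a symplectic
resolution of $A'$, and (T1), (T2) restrict to it.

(3): We may extend $\kappa$ so that it is algebraically closed and $Y$ exists.
First, $\rho$ is small. Indeed, by Lemma 3 (3), an exceptional divisor would lie
in $\{\ell(y)=0\}\subset Y$ for a non-zero linear form $\ell$. But this subscheme
is irreducible and birational to its image. So any derivation $\xi$ of $A$
extends to $Y$.

Assume that $\xi$ preserves $(y)$ and that $\xi f$ is a unit for some $f\in\m$.
Since $\xi$ is tangent to $\{y=0\}$, the relative differential $df$ has no zero
on $E$. Hence $H_f$ has none. On the other hand, $H_f$ preserves $\m$, so it is
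tangent to $E$. It lifts to an ample line bundle because $H^1(\cO_Y)=0$. By the
Borel fixed point theorem it has a zero on $E$, which is a contradiction.\qd

\stm{Proposition 5} {\em A twistor germ can be written as
$A=\kappa[[z]]/I$, where the variables $z_i$ are homogeneous and have weights
$w_i\in\Q$, so that the following hold. The $y_j$ are among the variables and
have weight $1$. The ideal $I$ is generated by power series homogeneous for both
the degree and the weight. The bracket has weight $-1$.}

\pf By Lemma 4 (2) we may assume that the bracket vanishes at the origin, giving
the weight $1/2$ to the variables $p,q$. Apply Lemma 3 (1) to
$\sum y_j\,\partial/\partial y_j$. After a field extension we get a derivation
$\xi$ such that
$$\xi y_j=y_j,\qquad \xi\{a,b\}=\{\xi a,b\}+\{a,\xi b\}-\{a,b\}.$$
These equations are affine linear in $\xi$. Apply a $\kappa$-linear projection
of the extension field onto $\kappa$, and take the component of degree $0$. This
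gives a solution over $\kappa$ that preserves the degree. It preserves $\m$ by
Lemma 4 (3).

Over $\bar\kappa$, decompose each $A/\m^k$ into generalized eigenspaces of $\xi$.
Choose a Galois invariant $\Q$-linear map $\epsilon:\bar\kappa\to\Q$ with
$\epsilon(1)=1$, for example the normalized trace followed by a projection
$\kappa\to\Q$. Give the weight $\epsilon(a)$ to the generalized eigenspace with
eigenvalue $a$. These gradings descend to $\kappa$ and are compatible as $k$
varies. The $y_j$ have weight $1$ and the bracket has weight $-1$. Choosing
homogeneous generators of $\m$ and of $I$ completes the proof.\qd

The weights may be zero or negative. Let $z^+$, $z^-$, $z^0$ be the variables of
positive, negative and zero weight. A power series of pure weight lies both in
$\kappa[z^+][[z^0,z^-]]$ and in $\kappa[z^-][[z^0,z^+]]$. So the generators of
$I$ define Poisson formal schemes
$$\mathfrak Z^{\pm}:=\mathrm{Spf}\,\kappa[z^{\pm}][[z^0,z^{\mp}]]/I.$$
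Their underlying varieties $Z^{\pm}$ are affine cones. Let $z\in Z^{\pm}$ be a
point, not necessarily closed, that is fixed by the cyclic group. We extend the
scalars to $\kappa(z)$ and write $A_z$ for the completed local ring at the
resulting rational point.

\stm{Lemma 6} (1) {\em If $z\neq0$ and $y(z)=0$, then $A_z$ is a twistor germ of
type $(n,r)$ whose bracket does not vanish at the origin.}

(2) {\em If $z\in Z^+$ and $y(z)=(1,0,\dots,0)$, then $A_z/(y_1-1)$ is a twistor
germ of type $(n,r-1)$.}

\pf Let $\kappa'\supset\kappa(z)$ be a field over which $Y$ is defined, and take
$N$ with all $Nw_i\in\Z$. The formulas $z_i=s^{\pm Nw_i}z_i(z)$ define a prime
ideal of $(A\hat\otimes\kappa')[[s]]$. Since $I$ is homogeneous, rescaling the
variables identifies the completed local ring at this prime with
$A_z\hat\otimes\kappa'((s))$. By excellence, the homomorphism from
$A\hat\otimes\kappa'$ to this ring is regular. It identifies the differentials,
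and it multiplies $\sigma$ and the $y_j$ by the same constant. So the pull-back
of $Y$ is a symplectic resolution, on which (T1) and (T2) still hold.

In case (1), the derivation $\sum w_iz_i\,\partial/\partial z_i$ preserves $(y)$
but not the maximal ideal of $A_z$. We conclude by Lemma 4 (3). In case (2),
restrict the resolution to $y_1=1$. Its period is
$c_1(\lambda_1)+\sum_{j\geq2}y_jc_1(\lambda_j)$. Lemma 3 (3) at the closed point
and Lemma 3 (2) show that $\lambda_1=0$ on this resolution. Hence (T1) and (T2)
hold with $\lambda_2,\dots,\lambda_r$.\qd

\section{Volumes of twistor germs}

Let $A$ be a twistor germ of type $(n,r)$, and let $\tau$ be one more variable
with a degree. Let
$$p_j=\tau^{e_j}+(\mbox{higher terms})\in\kappa[[\tau]],\qquad
0<e_1<\dots<e_r,$$
be homogeneous, of the same degree as $y_j$. For $b>0$ congruent to $\deg\tau$,
let $W(b)\in\cM_{\kappa}$ be the volume of the locus
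$$\tau\sim\pi^b,\qquad y_j=p_j(\tau)\quad(1\leq j\leq r)$$
in the rigid variety of $A[[\tau]]$, for the form $\sigma^n\wedge\dlog\tau$. On
this locus the $y_j$ have distinct finite valuations, so it is smooth by
Lemma 4 (1).

\stm{Theorem 7} {\em The function $W$ has slopes in}
$$\Big\{\Big(\sum k_je_j\Big)b\ ;\ k_j\in\Z_{\geq0},\ \sum k_j\leq n\Big\}.$$

\pf If $r=0$, then $W$ is constant. For $r\geq1$ we prove a statement in two
variables. Let $q_1=1,q_2,\dots,q_r\in\kappa[[\tau]]$ have leading coefficient
$1$ and orders $0=d_1<\dots<d_r$. Assume that $q_j$ is homogeneous of degree
$\deg y_j-\deg y_1$. For $m>0$ congruent to $\deg y_1$, let $V(m,b)$ be the
volume of
\begin{equation}\label{locus}
\tau\sim\pi^b,\qquad y_1\sim\pi^m,\qquad y_j=q_j(\tau)y_1
\end{equation}
for the form $\sigma^n\wedge\dlog y_1\wedge\dlog\tau$. Put
$$\Sigma_n:=\Big\{\Big(\sum k_j\Big)m+\Big(\sum k_jd_j\Big)b\ ;\
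k_j\in\Z_{\geq0},\ \sum k_j\leq n\Big\}.$$

{\bf Claim}. {\em $V$ has slopes in $\Sigma_n$.}
\vspace{0.12cm}

The claim implies the theorem for the same germ. Indeed, take $q_j=p_j/p_1$ and
$m=e_1b$, and put $u:=y_1/p_1(\tau)$. The substitution
$z_i\mapsto u^{-w_i}z_i$, defined by the binomial series, identifies
(\ref{locus}) with the product of the disc $\{u\sim1\}$ and the locus defining
$W(b)$. So $W(b)=V(e_1b,b)$.

We prove the claim by induction on $n+r$, for all fields at once. If the bracket
does not vanish at the origin, then by Lemma 4 (2) $V$ is a constant power of
$\LL$ times the function attached to $A'$. In that case $V$ has slopes in
$\Sigma_{n-1}$. For a general $A$ we proceed as follows.
\vspace{0.12cm}

(i) For rational $\epsilon$ with $0\leq\epsilon<m$, consider the box
$$B(\epsilon):=\{v(z_i)>\epsilon w_i\ \mbox{for all }i\}.$$
The equations of $A$ converge on it, since they have pure weight. Let
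$V^{\epsilon}(m,b)$ be the volume of the locus in $B(\epsilon)$ cut out by them
and by (\ref{locus}). Thus $V^0=V$. Let $A(\epsilon)$ be the twistor germ
obtained from $A$ by subtracting $\epsilon w_i$ from the degree of $z_i$. The
substitution $z_i\mapsto\pi^{\epsilon w_i}z_i$ multiplies $\sigma$ by
$\pi^{\epsilon}$, so
\begin{equation}\label{scale}
V^{\epsilon}(m,b)=\LL^{-n\epsilon}\,V_{A(\epsilon)}(m-\epsilon,b).
\end{equation}

The unramified points of $B(\epsilon)$ change only at a discrete set of values
of $\epsilon$, independent of $m$ and $b$. Let $\delta>0$ be small. After the
same substitution, $B(\epsilon-\delta)$ is given by $v(z^+)\geq0$ and
$v(z^0),v(z^-)>0$. It therefore corresponds to $\mathfrak Z^+$. Likewise
$B(\epsilon+\delta)$ corresponds to $\mathfrak Z^-$, while $B(\epsilon)$ is the
tube of the vertex in either. Hence
\begin{equation}\label{wall}
V^{\epsilon\mp\delta}(m,b)-V^{\epsilon}(m,b)
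=\LL^{-n\epsilon}\,V^{\pm}_{\epsilon}(m-\epsilon,b),
\end{equation}
where $V^{\pm}_{\epsilon}$ is the volume of the locus (\ref{locus}) in the tube
of $(Z^{\pm}\setminus\{0\})\cap\{y=0\}$, formed with the degree of
$A(\epsilon)$.

Lemma 1 applies to this last volume, relative to $Z^{\pm}$, with the functions
$y_1$ and $\tau$. The smoothness that it requires follows from Lemma 4 (1),
because a small rescaling moves any point into the open unit ball. The fiber at
a point $z$ is zero if $z$ is not fixed by the cyclic group, and is otherwise
the function $V$ of $A_z$. By Lemma 6 (1), it has slopes in $\Sigma_{n-1}$. By
Lemma 2, {\em $V^{\pm}_{\epsilon}$ has slopes in $\Sigma_{n-1}$}. (For $n=0$ it
is zero.)
\vspace{0.12cm}

(ii) Take $N$ with all $Nw_i\in\Z$, so that $A(N)=A$. Replace $m$ by $m+N$ and
move $\epsilon$ from $0$ to $N$. By (\ref{scale}) and (\ref{wall}), {\em the
function
$$V(m+N,b)-\LL^{-nN}V(m,b)$$
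has slopes in $\Sigma_{n-1}$.}
\vspace{0.12cm}

(iii) Now fix $m$ and move $\epsilon$ from $0$ to $m-\delta$. As in (i),
$\LL^{nm}V^{m-\delta}(m,b)$ is the volume of the locus
$$\tau\sim\pi^b,\qquad y_1\sim1,\qquad y_j=q_j(\tau)y_1$$
in the tube of $Z^+\cap\{y=(1,0,\dots,0)\}$. Rescaling by $y_1$ splits off a
disc, so we may impose $y_1=1$. The fiber of this volume at a fixed point $z$ is
then the function $W$ of the germ $A_z/(y_1-1)$, for the series $q_2,\dots,q_r$.
By Lemma 6 (2), the induction hypothesis applies to it. Using Lemmas 1 and 2 and
(\ref{wall}), we find that {\em $V(m,\cdot)$ has slopes $cb$, where
$c=\sum_{j\geq2}k_jd_j$ and $\sum_{j\geq2}k_j\leq n$.}
\vspace{0.12cm}

(iv) The operators (\ref{slope}) that kill the function in (ii) generate an
ideal in a polynomial ring of shift operators. Let $\theta$ be one of finitely
many generators. Then
$$(\theta V)(m+N,b)=\LL^{-nN}(\theta V)(m,b).$$
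So $\theta V$ is determined by its restrictions to finitely many lines
$m=\mathrm{const}$. By (iii), it has slopes $nm+cb$ with $c$ as there. These
forms belong to $\Sigma_n$, with $k_1=n-\sum_{j\geq2}k_j$. As this holds for
every $\theta$, the function $V$ has slopes in $\Sigma_n$.\qd

\section{Minimal models}

In this section $X$ is a projective family of hyperk\"ahler manifolds over a
punctured algebraic curve, with local parameter $t$ at the puncture. By
[N-X, \S 2.2], $X$ extends to a projective $\Q$-factorial model $\cX$, with
special fiber $\sum N_iD_i$, such that $(\cX,\sum D_i)$ is dlt and
$K_{\cX}+\sum D_i$ is $\Q$-linearly trivial over the curve.

Choose $N$, divisible by all the $N_i$, such that $X$ has a semistable model
after the base change $t=\tau^N$. Choose $e_0\in\Z$ so that
$\sigma':=\tau^{-e_0}\sigma$ generates $F^2$ of the canonical extension of
$H^2$. The group $\mu_N$ acts on the central fiber of this extension through the
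semisimple part of the monodromy. Hence {\em $e_0/N$ is a monodromy exponent}.

By Verbitsky [Ve], the cup product
\begin{equation}\label{verb}
\mathrm{Sym}^nH^2\to H^{2n}
\end{equation}
is injective. So $\sigma'^n$ generates $F^{2n}$ of the canonical extension of
$H^{2n}$. By [St], $\sigma'$ is a relative logarithmic form on the semistable
model, and $\sigma'^n$ is not divisible by $\tau$ there. Two consequences
follow. First, $\sigma'\wedge\dlog\tau$ has logarithmic poles along every
divisor on every model. Second, $\sigma'^n\wedge\dlog\tau$ generates the log
canonical sheaf of the normalized base change of $\cX$. Indeed, its divisor is
$c\cdot\mathrm{div}(\tau)$ for some $c$. By log canonicity, $c$ is the minimum
over all vertical divisors of the logarithmic order divided by the order of
$\tau$, and the semistable model shows that this minimum is $0$.
\vspace{0.15cm}

{\bf Kummer charts}. Take a point of $\cX$ lying on exactly $D_1,\dots,D_k$. On a
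small affine neighborhood write $MD_i=\mathrm{div}(f_i)$. Adjoin $\tau$ and
$t_i:=f_i^{N_i/MN}$ for $i\geq2$, normalize, and put
$t_1:=\tau/(t_2\cdots t_k)$. We get a finite cover $\cZ$ with abelian group $G$.
It is \'etale where $\tau\neq0$, and the action on $t_1,\dots,t_k$ embeds $G$ in
$\G^k$.

The divisors $\mathrm{div}(t_i)$ are reduced, and the pair
$(\cZ,\sum\mathrm{div}(t_i))$ is log canonical. Hence $\cZ$ is klt, and in
particular Cohen-Macaulay. The scheme $\mathcal W:=\{t_1=\dots=t_k=0\}$ is
generically smooth, because $(\cX,\sum D_i)$ is dlt. Its components are minimal
lc centers. Recall that an intersection of lc centers is a union of lc centers,
and that a minimal lc center is normal with rational singularities
([Ko], [F-G]). So $\mathcal W$ has rational Gorenstein singularities, and
$(t_1,\dots,t_k)$ is flat along it. By [El], the nearby fibers and all the
intersections $\cZ_I:=\{t_i=0;\ i\in I\}$ have rational singularities near
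$\mathcal W$. Wherever $(t_1,\dots,t_k)$ is smooth, $\sigma'$ is a closed
non-degenerate logarithmic form relative to $\tau$.

We shall use the following fact.
\vspace{0.12cm}

(R) {\em Let $U$ be a small ball around a point of a complex variety with
rational singularities, and let $U^{\circ}\subset U$ be smooth and Zariski open,
with complement of codimension $c$. If $c\geq2$, then $H^1(U^{\circ},\Q)=0$. If
$c\geq3$, then $H^2(U^{\circ},\Q)$ is spanned by the classes of Weil divisors on
an \'etale neighborhood of the point.}
\vspace{0.12cm}

In fact, $H^i(U^{\circ})=IH^i(U)$ for $i<c$, so this group is a quotient of $H^i$
of a resolution $\tilde U$. The exponential sequence gives $H^1(\tilde U,\Z)=0$
and $H^2(\tilde U,\Z)=\Pic(\tilde U)$. By Artin approximation, the restriction
of a line bundle to the central fiber of $\tilde U$ extends over an \'etale
neighborhood.

In Lemmas 8, 9 and Proposition 11, we fix a closed point $z\in\mathcal W$ and
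shrink $\cZ$ around it as needed.

\stm{Lemma 8} {\em There are functions $\phi_1,\dots,\phi_l$ vanishing at $z$
such that
$$f:=(t_1,\dots,t_k,\phi_1,\dots,\phi_l):\cZ\to B:=\mathbf A^{k+l}$$
is flat, is smooth where $\tau\neq0$, and has fibers with rational
singularities. On the smooth locus $\cZ^{\circ}$ of $f$, the form $\sigma'$
restricts to a symplectic form relative to $B$. The pair
$(\cZ,\sum\mathrm{div}(t_i)+\sum\mathrm{div}(\phi_j))$ is log canonical, with
minimal center $f^{-1}(0)$.}

\pf By normality, the inverse of $\sigma'$ defines regular Poisson brackets among
functions and the symbols $\log t_2,\dots,\log t_k$. Their values at $z$ give a
skew form on $\C^{k-1}\oplus\m_z/\m_z^2$. We claim that its radical meets
$\C^{k-1}$ trivially. Along the regular part of $\mathcal W$, write
$$\sigma'=\sum_{i<j}B_{ij}\,\dlog t_i\wedge\dlog t_j
+\sum_i\dlog t_i\wedge\beta_i+\sigma_{\mathcal W}\qquad(i,j\geq2),$$
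with $(B_{ij})$ skew. Since $\sigma'$ is closed, the $B_{ij}$ are constant and
the $\beta_i$ are closed. By (R), $\beta_i=d\psi_i$ for holomorphic functions
$\psi_i$ on $(\mathcal W,z)$. Let $H$ be the Hamiltonian field of
$\sum c_i\log t_i$. The coefficient of $\dlog t_i$ in $\iota_H\sigma'$ gives
$$\pm c_i=\sum_jB_{ij}H(\log t_j)+H(\psi_i).$$
If $(c_i)$ is in the radical, the right hand side vanishes at $z$. This proves
the claim.

Choose the $\phi_j$ so that, together with the $\log t_i$ for $i\geq2$, they give
a basis modulo the radical. The matrix of their brackets is invertible near $z$.
So suitable combinations of their Hamiltonian fields are dual to the forms
$\dlog t_i$ and $d\phi_j$. This shows that $f$ is smooth where $\tau\neq0$, and
that $\sigma'$ is non-degenerate on the relative tangent bundle of
$\cZ^{\circ}/B$. The fields dual to the $d\phi_j$ kill all the $t_i$. Their
flows split off a factor $\C^l$ from the germ $(\cZ,z)$ over $\mathbf A^k$,
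and the remaining assertions follow.\qd

The complement of $\cZ^{\circ}$ has codimension at least $3$ in $\cZ$ and at
least $2$ in each $\cZ_I$. Let $U$ be a small ball around $z$. We use the
superscript $\circ$ for intersections with $\cZ^{\circ}$, and put
$U_0:=U\cap\{\tau=0\}$, $U_I:=U\cap\cZ_I$. Let $M_z$ be the Milnor fiber of
$\tau$ at $z$.

\stm{Lemma 9} {\em The monodromy on $H^2(M_z,\Q)$ has finite order. Its
invariants are spanned by the image of $H^2(U^{\circ},\Q)$ and the classes
$\dlog t_i\wedge\dlog t_j$, suitably normalized.}

\pf Let $\psi$ be the complex of nearby cycles on $U_0$, so that
$H^2(M_z)=\HH^2(U_0,\psi)$. Along $U_0^{\circ}$ the function $\tau$ is
semistable, and there are exact sequences
$$0\to\mathcal H^q\psi\to\bigoplus_{|I|=q+1}\Q_{U_I^{\circ}}
\to\bigoplus_{|I|=q+2}\Q_{U_I^{\circ}}\to\cdots.$$
Each $U_I^{\circ}$ is connected, and it has $H^1=0$ by (R). Since a simplex is
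acyclic, $H^1(U_0^{\circ},\mathcal H^1\psi)=0$, and
$H^0(U_0^{\circ},\mathcal H^2\psi)$ is spanned by the
$\dlog t_i\wedge\dlog t_j$. Hence $\HH^2(U_0^{\circ},\psi)$ is spanned by these
classes and by $H^2(U_0^{\circ},\Q)$. So its monodromy is trivial.

Let $i:T\to U_0$ be the inclusion of the complement of $U_0^{\circ}$; its
codimension is at least $2$. Choose a general point $x$ on each component of $T$
of codimension exactly $2$. Only one $t_i$ vanishes at $x$, and a transversal
slice is a smoothing of a rational double point. Its Milnor fiber $M_x$ has
definite intersection form. So the monodromy on $H^2(M_x)$ is finite, and
$H^2_c(M_x,\Q)\to H^2(M_x,\Q)$ is injective.

Since $\psi[2n]$ is perverse, $i^!\psi$ has no cohomology in degrees less than
$2$. For the same reason, a section of $\mathcal H^2i^!\psi$ is determined by
its germs in the stalks $H^2_c(M_x)$. It follows that
$$\HH^2(U_0,\psi)\to\HH^2(U_0^{\circ},\psi)\oplus\bigoplus_xH^2(M_x)$$
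is injective. This proves the first assertion.

By the Wang sequence, an invariant class comes from $H^2(U\setminus U_0)$. Now
$U\setminus U_0$ is the complement of a normal crossing divisor in $U^{\circ}$.
The components $U_i^{\circ}$ have $H^1=0$, and their pairwise intersections are
connected. The Leray spectral sequence of the inclusion gives the second
assertion.\qd

\stm{Lemma 10} {\em Let $s:Y\to\mathbf A^1$ be a flat morphism of complex
varieties, smooth where $s\neq0$, whose fiber $Y_0$ has rational singularities.
Let $\sigma$ be a relative symplectic form on the smooth locus $Y^{\circ}$ of
$s$. Assume that $\sigma$ is exact on all the Milnor fibers at a point
$x\in Y_0$. Then $Y_0$ is smooth at $x$.}

\pf We work with analytic germs at $x$. The cohomology of
$\Omega^{\cdot}_{Y/\mathbf A^1,x}[1/s]$ is the regular meromorphic connection
attached to the cohomology of the Milnor fibers. (After a base change, this is
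the local computation of [St] on a semistable resolution, followed by proper
push-forward.) So $\sigma=d\theta$ for a relative $1$-form $\theta$ on
$Y^{\circ}$ with a pole along $Y_0$, say of order $p$.

If $p>0$, then $s^p\theta$ restricts to a closed form on the regular part of
$Y_0$. By (R), this restriction is $dh$ for a function $h$ on $Y_0$. Extend $h$ to
$Y$ and subtract $s^{-p}dh$ from $\theta$. This lowers $p$, so we may assume
that $\theta$ has no pole.

Since $Y$ is Cohen-Macaulay and $Y\setminus Y^{\circ}$ has codimension at least
$3$, we have $H^1(Y^{\circ},\cO)=0$. So $\theta$ lifts to an absolute $1$-form
$\tilde\theta$. The kernel of $d\tilde\theta$ is spanned by a vector field $\xi$
with $\xi(s)=1$. It extends to $Y$ by normality, and its flow identifies
$(Y_0,x)$ with a germ of a smooth fiber.\qd

\stm{Proposition 11} {\em After replacing $\cZ$ by an \'etale neighborhood of
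$z$, there is a small projective morphism $\rho:Y\to\cZ$ such that $Y$ is smooth
over $B$ and $\sigma'$ is a symplectic form on $Y/B$. Near $E:=\rho^{-1}(z)$ the
period is
$$[\sigma']=c_1(\lambda(\tau)),\qquad
\lambda(\tau)\in\Pic(Y)\otimes\tau\C\{\tau\}.$$
The coefficients of $\lambda(\tau)$ are integrals of $\sigma'$ over flat families
of rational $2$-cycles in the fibers of $X$. Moreover,
$\lambda(\tau)\cdot C\neq0$ for every non-zero effective $1$-cycle $C$ in $E$.}

\pf (i) The monodromy of $X$ around $\tau=0$ is unipotent. By Lemma 9, the image
of $H^2(X_t)$ in $H^2(M_z)$ is therefore invariant. So, modulo the classes
$\dlog t_i\wedge\dlog t_j$, the class of $\sigma'$ on the Milnor fibers is the
restriction of a holomorphic function $\lambda(\tau)$, $\tau\neq0$, with values in
$H^2(U^{\circ},\C)$. Let $\Lambda\subset H^2(U^{\circ},\Q)$ be the smallest
subspace whose complexification contains these values. By (R), it has a basis of
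divisors $L_1,\dots,L_a$ on an \'etale neighborhood.

On a klt variety, the algebra $\bigoplus_m\cO(mL)$ of any Weil divisor $L$ is
finitely generated ([BCHM]). Its Proj is a small modification on which $L$ is
$\Q$-Cartier and relatively ample. Apply this to $L_1,\dots,L_a$ in turn. We get
a small projective $\rho:Y\to\cZ$ such that all of $\Lambda$ is $\Q$-Cartier on
$Y$, and some element of $\Lambda$ is $\rho$-ample. It is an isomorphism over
$\cZ^{\circ}$.

(ii) The pair of Lemma 8 pulls back to a log canonical pair on $Y$. The fiber
$Y_0$ over $0\in B$ is a union of lc centers, each of which must dominate
$f^{-1}(0)$. As $\rho$ is an isomorphism over the generic point of $f^{-1}(0)$,
the fiber $Y_0$ is generically reduced and is itself a minimal lc center. Since
$Y$ is Cohen-Macaulay, $Y\to B$ is flat near $E$, and $Y_0$ has rational
singularities. Since $\rho$ is small, $\sigma'$ extends to a relative symplectic
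form on the whole smooth locus of $Y\to B$.

On a small ball around a point $x\in E$, the classes in $\Lambda$ vanish. The
forms $\dlog t_i$ vanish on the fibers of $f$. Hence Lemma 10 applies at $x$ to
the restriction of $Y$ to the line $t_1=\dots=t_k=s$, $\phi=0$. Thus $Y\to B$ is
smooth along $E$.

(iii) By the relative Poincar\'e lemma, the period near $E$ lies in
$H^2(E,\C)\otimes\cO^{an}_{B,0}$. It is computed by moving the $2$-cycles of $E$
into nearby fibers of $f$, so it equals $c_1(\lambda(\tau))$ for $\tau\neq0$.
Since $\rho$ is small and $Y$ is smooth, $H^2(E,\Q)=H^2(U^{\circ},\Q)$. Hence
$\lambda$ is holomorphic at $0$, and its coefficients are integrals as stated.
We have $\lambda(0)=0$ by Lemma 3 (3) and (2). Finally, an effective cycle
$C\neq0$ defines a non-zero rational linear form on $\Lambda$, since $\Lambda$
contains an ample class. By the minimality of $\Lambda$, the function
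$\lambda(\tau)\cdot C$ is not zero.\qd

The group $G$ need not act on $Y$. To deal with this we use the following
relative form of the theorem of Kaledin and Verbitsky [K-V] (see also
[Na, \S 3]).

\stm{Lemma 12} {\em Let $Y$ be smooth over an affine variety $B$, with a relative
symplectic form, and assume that $H^1(Y,\cO_Y)=0$. Then a formal symplectic
deformation of $Y/B$ with parameters $s=(s_1,\dots,s_r)$ is determined up to
isomorphism by its period in $\HH^2(Y,\Omega^{\cdot}_{Y/B})[[s]]$. If also
$H^2(Y,\cO_Y)=0$, then every series with constant term $[\sigma]$ is a period.}

\pf The period is defined by the Gauss-Manin connection in the direction of $s$.
Under $\Theta_{Y/B}\cong\Omega^1_{Y/B}$, the liftings over a small extension are
obstructed in $\HH^3(\Omega^{\geq1})$, and they form a torsor under
$\HH^2(\Omega^{\geq1})$. The difference of two liftings maps to the difference
of their periods in $\HH^2(\Omega^{\cdot})$. This map is injective when
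$H^1(\cO_Y)=0$, so an isomorphism can be extended order by order.

The image of the obstruction in $\HH^3(\Omega^{\cdot})$ is the obstruction to
lifting the period, which is zero. If $H^2(\cO_Y)=0$, then
$\HH^3(\Omega^{\geq1})\to\HH^3(\Omega^{\cdot})$ is injective and
$\HH^2(\Omega^{\geq1})\to\HH^2(\Omega^{\cdot})$ is surjective. This gives the
existence.\qd

We also need twisted forms of $\cZ$. Let $\gamma_1,\dots,\gamma_k$ be the
coordinates of $\G^k$, and put
$$\cZ^{\dagger}:=(\cZ\times\G^k)/G\to\G^k/G.$$
Let $c$ be a point of $\G^k/G$ with values in a finitely generated extension
$\kappa$ of $\C$. The fiber $\cZ_c$ is a $\kappa$-form of $\cZ$, with an action
of $G$. It carries the functions $t_i/\gamma_i$ and the correspondingly rescaled
$\tau$ and $\sigma'$. On $\cZ_c$ we keep the names $t_i$, $\tau$, $\sigma'$ for
these.

\stm{Theorem 13} {\em Let $z\in\cZ_c(\kappa)$ satisfy $t_1=\dots=t_k=0$, and let
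a cyclic group $\mu$ acting through $G$ fix $z$. Give
$R:=\hat\cO_{\cZ_c,z}$ the degree defined by $\mu$. Then there are a twistor
germ $A$ of type $(n',r)$ with $n'\leq n$, series $p_j$ as in \S 4, and an
isomorphism preserving the degree
$$R\cong A[[t_1,\dots,t_k,\phi_1,\dots,\phi_l]]/(y_j-p_j(\tau))_{1\leq j\leq r}.$$
The form $\sigma'^n\wedge\dlog\tau$ is a unit multiple of
$\sigma_A^{n'}\wedge\bigwedge\dlog t_i\wedge\bigwedge d\phi_j$. Each
$(e_0+e_j)/N$ is a monodromy exponent of $X$.}

\pf (i) Identify $\bar\kappa$ with $\C$ over a countable field of definition of
all our data. Then $z$ becomes a closed point of $\cZ$, and the results above
apply. In Lemma 8 the $\phi_j$ were chosen by linear algebra, so we can take them
homogeneous and defined over $\kappa$. Put $Q:=\kappa[[t_1,\dots,t_k,\phi]]$.
Then $R$ is a Poisson $Q$-algebra. Over $\bar\kappa$, Proposition 11 gives a
symplectic resolution $\hat Y$ of $R/Q$. By GAGA on the thickenings of $E$ and
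the theorem on formal functions, its period is $c_1(\lambda(\tau))$.

(ii) Let $\hat Y^{\circ}\subset\hat Y$ be the part over $\cZ^{\circ}$. It has the
same Picard group, and both $\mu$ and the Galois group act on it. We claim that
$$c_1:\Pic(\hat Y^{\circ})\otimes Q_{\bar\kappa}\to
\HH^2(\hat Y^{\circ},\Omega^{\cdot}_{\hat Y/Q})$$
is injective. On $\hat Y$, a non-trivial relation among Chern classes can be
differentiated until one coefficient is a unit, which contradicts Lemma 3 (2).
Next, $\HH^2(\hat Y,\Omega^{\cdot})=\HH^2(\hat Y,\Omega^{\geq1})$ injects into
$\HH^2(\hat Y^{\circ},\Omega^{\geq1})$, because the complement of
$\hat Y^{\circ}$ has codimension at least $2$. The last group injects into
$\HH^2(\hat Y^{\circ},\Omega^{\cdot})$ because $H^1(\hat Y^{\circ},\cO)=0$; here
we use that $R$ is Cohen-Macaulay and that the complement in $\Spec R$ has
codimension at least $3$. The claim follows.

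Hence $\lambda(\tau)$ is determined by $\sigma'$, and it transforms as $\sigma'$
does under $\mu$ and the Galois group. Write
$\lambda(\tau)=\sum_{j=1}^rp_j(\tau)\lambda_j$, where the
$p_j=\tau^{e_j}+\cdots$ form the reduced echelon basis of the span of its
coefficient functions. This basis is unique. So the $p_j$ are homogeneous and
lie in $\kappa[[\tau]]$, and the $\lambda_j$ are Galois invariant eigenvectors of
$\mu$.

By Proposition 11, $\tau^{e_0}p_j(\tau)$ is the integral of $\sigma$ over a flat
family of complex $2$-cycles. The space of such integrals is a quotient of the
monodromy representation on $H_2(X_t,\C)$. Our integral is a series in $t^{1/N}$
containing the term $t^{(e_0+e_j)/N}$. Therefore $(e_0+e_j)/N$ is a monodromy
exponent.

(iii) Choose a finite Galois extension $\kappa'/\kappa$ over which $Y$ and the
$\lambda_j$ are defined, and put
$\Gamma:=\mu\times\mathrm{Gal}(\kappa'/\kappa)$. We may take the \'etale
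neighborhood in Proposition 11 affine and $\Gamma$-stable. By averaging, we may
assume that the $\lambda_j$ transform as in (ii) already in
$\Pic(\cZ^{\circ})\otimes\kappa'$.

By Lemma 12, $Y/B$ has a formal deformation $\mathfrak Y$ with period
$[\sigma']+\sum s_jc_1(\lambda_j)$. Give $s_j$ the degree of $p_j$. The
restriction of this period to $\cZ^{\circ}$ transforms under $\Gamma$ as
$\sigma'$ does, and $H^1(\cZ^{\circ},\cO)=0$. By the uniqueness in Lemma 12,
every element of $\Gamma$ lifts to $\mathfrak Y|_{\cZ^{\circ}}$. The lifts of the
identity form a pro-unipotent group, so the lifts can be chosen to form an action
of the finite group $\Gamma$. Thus $\Gamma$ acts on
$H^0(\mathfrak Y|_{\cZ^{\circ}},\cO)=H^0(\mathfrak Y,\cO)$.

Complete this ring at $z$ and take Galois invariants. We get a Poisson
$Q[[s]]$-algebra $\tilde R$ with a degree, such that $\tilde R/(s)=R$. Line
bundles on $Y$ extend to $\mathfrak Y$. So, by the Grothendieck existence
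theorem, $\mathfrak Y$ gives a symplectic resolution of $\tilde R$ over
$\kappa'$. Its period is $\sum y_jc_1(\lambda_j)$, where $y_j:=s_j+p_j(\tau)$.

(iv) Use the $t_i$, $\phi_j$, $y_j$ as coordinates of $Q[[s]]$, and put
$A:=\tilde R/(t_1,\dots,t_k,\phi)$. Then (T1) holds for $A$. So does (T2), by
Proposition 11, since any contracted effective cycle specializes to one in $E$.

Let $x$ be one of the coordinates $t_i$, $\phi_j$. The period does not depend on
$x$. By Lemma 3 (1), $\partial/\partial x$ lifts to a Poisson derivation of
$\tilde R$, which we can take homogeneous and defined over $\kappa$. It gives an
isomorphism $\tilde R\cong(\tilde R/x)[[x]]$. Repeating this for each $x$, we get
$\tilde R\cong A[[t_1,\dots,t_k,\phi]]$. Setting $s=0$ gives the required
isomorphism. The two top forms in the statement generate the same invertible
sheaf on $\cZ^{\circ}$, so their ratio is a unit.\qd

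\section{The monodromy property}

\stm{Theorem 14} {\em Let $X$ be a hyperk\"ahler variety of dimension $2n$
over $K$. Then (\ref{mp}) holds for a finite set $S$, each element of which
is a sum of $n$ monodromy exponents.}

\pf Changing $\omega$ translates $S$ by an integer, so we take
$\omega=\sigma^n$.

(i) We may assume that $X$ is defined over an algebraic curve (cf.
[N-X, \S 4.2]). Indeed, take a projective model with simple normal crossings. By
N\'eron desingularization, this model, the divisors $E_i$, the form $\sigma$ and
the divisor of $\sigma^n$ are pulled back from a smooth $\C[t]$-scheme by an arc.
The family over this scheme may be taken smooth and hyperk\"ahler where $t\neq0$.
Replace the arc by an algebraic curve tangent to it. This does not change the
data in (\ref{snc}). It does not change the monodromy either, which in both cases
is the monodromy around the smooth divisor $t=0$. We now use the notation of
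\S 5.

(ii) Consider the points of the total space $\cX$ over $\C[[\pi]]$ with
$v(t)=d$. Let $a_d\in\cM_{\G}$ be the volume of this locus for
$\omega\wedge\dlog t$, the reduction map being the leading coefficient of $t$.
Compute it on a model with simple normal crossings, as in Lemma 1. We find that
$\sum a_dT^d$ is given by (\ref{snc}), with $\tilde E_J^{\circ}$ replaced by
$$(\tilde E_J^{\circ}\times\G)/\mu_{N_J}\to\G/\mu_{N_J}=\G,
\qquad N_J:=\gcd(N_j;\ j\in J).$$
Restrict these classes to the punctured formal disc at $0$ and apply the motivic
volume homomorphism $K_0(\mathrm{Var}_{\C((u))})\to\cM^{\hat\mu}$ of [N-P]. It
sends $\LL$ to $\LL$, and the twisted form of a $\hat\mu$-variety to the class of
that variety. So it sends $\sum a_dT^d$ to $Z_{X,\omega}(T)$. It therefore
suffices to prove the theorem for $\sum a_dT^d$.

(iii) Partition the special fiber of $\cX$ into finitely many locally closed
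pieces, each lying in an open stratum and in the image of one Kummer chart $\cZ$
for that stratum. It suffices to treat the points that reduce to one piece. For
such a point, put $\alpha_i:=v(t_i)>0$ on any lift to $\cZ$. The vector $\alpha$
lies in the cocharacter lattice of $\G^k/G$, and $d=Nb$ with
$b:=\sum\alpha_i$. Fix one of the finitely many classes of $\alpha$ modulo
$\Z^k$. It defines a degree on $\cZ^{\dagger}$, coming from a cyclic subgroup of
$G$, for which $t_i/\gamma_i$ has degree $\alpha_i$.

Where $\tau\neq0$, the variety $\cZ^{\dagger}$ is the product of $\cZ/G$ and the
torus with coordinates $t_i/\gamma_i$. So the locus
$$t_i/\gamma_i\sim\pi^{\alpha_i}\qquad(1\leq i\leq k)$$
in the rigid variety of $\cZ^{\dagger}$ is the product of a polydisc of volume
$1$ and the set of points of $\cX$ with the given $\alpha$. Let $g(b)$ be the sum
of the volumes of these loci, relative to $\cZ^{\dagger}$, over all $\alpha$ in
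our class with $\sum\alpha_i=b$. The contribution to $a_{Nb}$ is obtained by
restricting $g(b)$ over our piece and pushing it forward by
$(\prod\gamma_i)^N:\cZ^{\dagger}\to\G$. By Lemma 1, the values of $g$ lie in a
finitely generated module.

Let $z\in\cZ^{\dagger}$ be a fixed point over our piece, and let $c$ be its image
in $\G^k/G$, with values in $\kappa(z)$. Since $\G^k\to\G^k/G$ is \'etale, the
formal germ of $\cZ^{\dagger}$ at $z$ is the product of that of $\cZ_c$ and a
formal polydisc. Apply Theorem 13, and use $\tau,t_2,\dots,t_k$ in place of
$t_1,\dots,t_k$. The fiber of $g$ at $z$ becomes
$$g_z(b)=\LL^{a}\,P(b)\,\LL^{-ne_0b}\,W(b).$$
Here $\LL^a$ is the volume of the polydisc with coordinates $\phi_j$, the binomial
coefficient $P(b)$ counts the vectors $\alpha$, and $W$ is the function of \S 4.
By Theorem 7, the slopes of $g_z$ have the form
$$\Big(ne_0+\sum_{j\geq1}k_je_j\Big)b
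=\Big(k_0\,\frac{e_0}{N}+\sum_{j\geq1}k_j\,\frac{e_0+e_j}{N}\Big)d,$$
where $k_j\in\Z_{\geq0}$ and $\sum_{j\geq0}k_j=n$. The coefficient of $d$ is a sum
of $n$ monodromy exponents. By Lemma 2, $g$ itself has slopes of this kind.

(iv) Add up over the pieces and the classes of $\alpha$. We obtain sums
$s_1,\dots,s_q$ of $n$ monodromy exponents, and an integer $M\geq1$ with all
$Ms_i\in\Z$, such that
$$\prod_{i=1}^q(1-\LL^{-Ms_i}T^M)\cdot\sum_da_dT^d$$
is a polynomial. Take $S:=\{-s_1,\dots,-s_q\}$.\qd

\stm{Corollary 15} {\em Every hyperk\"ahler variety over $K$ has the
monodromy property. The required eigenvalues all occur on the middle
cohomology.}

\pf For $s\in S$, the number $\exp(2\pi is)$ is a product of $n$ monodromy
eigenvalues on $H^2$, so it is an eigenvalue on $\mathrm{Sym}^nH^2$. The
injection (\ref{verb}) commutes with the monodromy.\qd

\section{An example}

\stm{Example 16} Let a family of K3 surfaces acquire a node $z_1z_2+z_3^2=t$. The
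corresponding twistor germ is
$$A=\kappa[[z_1,z_2,z_3,y]]/(z_1z_2+z_3^2-y^2),$$
with $p_1=\tau=t^{1/2}$. All the weights are $1$. The $z_i$ have degree $0$, and
$y$ has degree $b=d/2$. The cone $Z^-$ is a point, and the punctured cone
$(Z^+\setminus\{0\})\cap\{y=0\}$ has class $\LL^2-1$. The quadric
$Z^+\cap\{y=1\}$ has class $\LL^2+\LL$, and it contributes only when $b\in\Z$.
The proof of Theorem 7 gives
$$W(b)=(\LL^2-1)\sum_{0<\epsilon<b,\ \epsilon\in\Z}\LL^{-\epsilon}+
\begin{cases}(\LL^2+\LL)\LL^{-b}&(b\in\Z),\\ 0&(b\notin\Z).\end{cases}$$
For even $d$ this is $\LL+1$, the class of the exceptional curve of the
simultaneous resolution. For odd $d$ it is $(\LL+1)(1-\LL^{(1-d)/2})$. So both
slopes allowed by Theorem 7 occur. The second gives the pole $-1/2$, which
corresponds to the eigenvalue $-1$ of the Picard-Lefschetz reflection (cf. the
quartic surface in [H-N 2]).

\end{document}
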